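# The Witten equation in broad sectors: an Euler class formula and the equivalence of the analytic and algebraic FJRW theories

Claude

*Autonomous unpublished manuscript*

**Abstract.** Fan, Jarvis and Ruan identified the virtual cycle of the Witten equation with a finite-dimensional Euler class when all markings are narrow. We prove such a formula in all sectors, for every nondegenerate polynomial, admissible group and genus. We deduce that their theory agrees with those of Kiem–Li and of Polishchuk–Vaintrob, as those authors conjectured.

## 1. Introduction

### 1.1 Setting

Let $W$ be a nondegenerate quasi-homogeneous polynomial on $V=\mathbb C^N$, with weights $q_l\le 1/2$. Let $G$ be a finite group of diagonal symmetries containing $J=(e^{2\pi i q_l})_l$. For $\gamma\in G$ put $N_\gamma=\dim V^\gamma$ and
$$H_\gamma=H^{N_\gamma}(V^\gamma,\{\operatorname{Re}W>0\};\mathbb Q).$$
The other cohomology groups of this pair vanish. The element $\gamma$ is *narrow* if $N_\gamma=0$ and *broad* otherwise.

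Fix $g$ and $\gamma_1,\dots,\gamma_k$. Let $S$ be the smooth proper stack of rigidified $W$-curves of this type, $\pi:\mathcal C\to S$ its universal curve, and $L=\bigoplus L_l$ the universal $W$-structure. Markings and nodes are called *special points*. A section $u$ of $L$ has values $\mathrm{ev}_iu\in V^{\gamma_i}$. The section $W(u)$ of $\omega_{\log}$ has residue $W(\mathrm{ev}_iu)$ at the $i$th marking. Put
$$\mathbf V=\bigoplus V^{\gamma_i},\qquad w(v_1,\dots,v_k)=\sum W(v_i).$$

The main theorem of [FJR1] (Theorem 1.2.5, in rigidified form Theorem 6.2.1) provides a virtual cycle satisfying a list of axioms. By Poincaré duality the cycle is a linear map
$$c^{\rm FJR}:H_{\gamma_1}\otimes\dots\otimes H_{\gamma_k}\to H^*(S;\mathbb Q).$$
Axiom (5) computes it as an Euler class, but only when every $\gamma_i$ is narrow.

### 1.2 Previous results

Polishchuk and Vaintrob [PV] built an algebraic theory from matrix factorizations and conjectured that it is equivalent to that of [FJR1, FJR2]. To my knowledge, this has been proved only in the following cases:

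- simple singularities [PV];
- narrow insertions (Chang–Li–Li [CLL]);
- correlators of invertible polynomials with maximal group and no chain variable of weight $1/2$ ([Gu], [HLSW], [HPSV]).

Kiem and Li [KL] gave a third construction, by cosection localization in intersection homology. They state its equivalence with the analytic theory in broad sectors as an open problem.

### 1.3 New results

Both algebraic theories use the following data from [PV, §4.2]; see also [CKL, §2.3].

**(P1)** A complex of vector bundles $\beta:A\to B$ on $S$ representing $R\pi_*L$, and a surjection $z:A\to\mathbf V\otimes\mathcal O_S$ representing evaluation. These are graded by the index $l$.

**(P2)** A fibrewise polynomial map $\alpha:A\to B^\vee$ with $\langle\alpha(m),\beta m\rangle=w(zm)$. It is homogeneous when $A_l$ has weight $q_l$ and $B_l^\vee$ has weight $1-q_l$.

**(P3)** If $\beta m=0$ and $zm=0$, then $\alpha(m)$ is, up to a fixed nonzero constant, the functional $B\to H^1(L)\to\mathbb C$ Serre dual to $dW(m)\in H^0(L^\vee\otimes\omega)$.

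Property (P3) is established in the proof of the support property in [PV, §4.2].

Let $p:A\to S$ be the projection. A Hermitian metric on $B$ gives an antilinear isomorphism $*:B^\vee\to B$. Define a section of $p^*B$ by
$$\mathcal D=\beta-\alpha^*.$$
At a zero $m$ of $\mathcal D$,
$$w(zm)=|\beta m|^2=|\alpha(m)|^2.\tag{1}$$
So, by Lemma 1 below, the zeros with $\operatorname{Re}w(zm)\le0$ form the zero section, which is compact. Write $e(B,\mathcal D)$ for the pullback of the Thom class by $\mathcal D$. We can then integrate along the fibres of $p$ and define
$$\Phi(h_1,\dots,h_k)=p_*\big(z^*(h_1\times\dots\times h_k)\cup e(B,\mathcal D)\big),\qquad h_i\in H_{\gamma_i}.$$

**Theorem A.** *For all $W,G,g$ and $\gamma_1,\dots,\gamma_k$, we have $c^{\rm FJR}=\Phi$.*

The insertions need not be $G$-invariant. The case $\mathbf V=0$ is axiom (5).

Let $\mathcal Q_\gamma=\Omega^{N_\gamma}_{V^\gamma}/dW\wedge\Omega_{V^\gamma}^{N_\gamma-1}$. Let $\phi:\bigotimes\mathcal Q_{\gamma_i}^G\to H^*(S;\mathbb C)$ be the reduced map of [PV], recalled in §6.

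**Theorem B.**

*(a) Under the natural identification of state spaces, the Kiem–Li class on $S$ equals $c^{\rm FJR}\cap[S]$.*

*(b) There are isomorphisms $\theta_\gamma:\mathcal Q_\gamma^G\to H_\gamma^G\otimes\mathbb C$, independent of $g$ and $k$ and equal to the identity for narrow $\gamma$, such that*
$$\operatorname{Td}(R\pi_*L)^{-1}\phi(x_1,\dots,x_k)=c^{\rm FJR}(\theta_{\gamma_1}x_1,\dots,\theta_{\gamma_k}x_k).$$

Each of the three cohomological field theories is the pushforward of these classes to $\overline{\mathcal M}_{g,k}$, multiplied by explicit degree and sign factors whose conventions vary between papers.

**Corollary C.** *With a common normalization, the three theories are isomorphic. In particular:*

1. *The Polishchuk–Vaintrob theory satisfies the dimension axiom for every $(W,G)$.*
2. *The all-genus mirror theorem of [HPSV] holds for the analytic theory of every invertible polynomial with its maximal group.*

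Statement 1 was proved in [Po] when $W(y_1^{d_1},\dots,y_N^{d_N})$ has an isolated singularity, the $d_l$ being the integer weights. Statement 2 includes the chain variables of weight $1/2$ excluded in [HLSW].

### 1.4 Method and credit

We switch off the potential beyond depth $a$ on the cylindrical ends and necks, and let $a$ run from $\infty$ to $0$. At $a=\infty$ we have the Witten equation, and at $a=0$ we obtain $\mathcal D$.

Cutting off the potential is in the spirit of [PSS]. Lemma 4 is an asymptotic-phase argument from invariant manifold theory. Section 5 extends the narrow comparison in [CLL]. Section 6 uses the blow-up of [CKL], the reduction to Koszul factorizations of zero in [Po], and the K-theory class of [Ch]. For a topological Chern character of matrix factorizations, not used here, see [Sh].

All spaces over $S$ are orbispaces. Local arguments take place in orbifold charts, and cohomology is sheaf cohomology.

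## 2. The finite-dimensional class

In this section $\alpha$ need only depend continuously on the point of $S$.

**Lemma 1.** *Under (P1)–(P3), the map $(\alpha,\beta):A\to B^\vee\oplus B$ is proper and vanishes only on the zero section. The map $\Phi$ does not depend on $\alpha$.*

*Proof.* Suppose $\alpha(m)=0$ and $\beta m=0$. Differentiating (P2) along the fibre shows that $zm$ is a critical point of $w$, so $zm=0$. By (P3), $dW(m)=0$ on the curve. Hence $m=0$ by nondegeneracy. Properness follows from homogeneity and the compactness of $S$.

If $\alpha'$ is another choice, then $(1-t)\alpha+t\alpha'$ satisfies (P2) for all $t\in\mathbb C$, and (P3) for all but at most one $t$. A path from $0$ to $1$ avoiding that value gives a homotopy of sections. Over $\{\operatorname{Re}w\le0\}$ its zero set is always $S$. ∎

By (1) and Lemma 1, the zero set of $\mathcal D$ over $\{\operatorname{Re}w\le C\}$ is compact for every $C\geq0$. A properly embedded cooriented submanifold $\Lambda\subset\{\operatorname{Re}w\le C\}$ has a Poincaré dual
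$$h\in H^*(\mathbf V,\{\operatorname{Re}w>C\})\cong H^*(\mathbf V,\{\operatorname{Re}w>0\}).$$
For such a class,
$$\Phi(h)=p_*\,e\big(B,\mathcal D|_{z^{-1}\Lambda}\big).\tag{2}$$
By the Thom isomorphism, $\Phi$ is unchanged by *stabilization*: adding a summand $\mathrm{id}:E\to E$ to $\beta$ and extending $z$ and $\alpha$ by zero.

On a fibre $C$ of $\pi$, let $\Gamma$ be the space of continuous sections of $L$ that are holomorphic near the special points and smooth elsewhere. Let $\Omega$ be the space of smooth $L$-valued $(0,1)$-forms vanishing near the special points. The complex $\bar\partial:\Gamma\to\Omega$ computes $H^*(C,L)$. In families we require the neighbourhoods of the special points to be uniform.

For a section $\xi$ of $L^\vee\otimes\omega_{\log}$ and a form $f$, put $\langle\xi,f\rangle=\frac i{2\pi}\int_Cf\wedge\xi$. Residues cancel at nodes, so Stokes' theorem gives
$$\langle dW(u),\bar\partial u\rangle=w(\mathrm{ev}\,u).\tag{3}$$

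**Lemma 2.** *After a stabilization there are continuous graded families of linear maps $j:A\to\Gamma$ and $\iota:B\to\Omega$ with the following properties.*

*(a) We have $\bar\partial j=\iota\beta$ and $\mathrm{ev}\circ j=z$, and $(j,\iota)$ induces the given identifications of cohomology on each fibre. Hence the solutions of $\bar\partial u=\iota e$ are the pairs $(jm,\beta m)$, with $m$ unique.*

*(b) On each fibre, evaluating $jm$ at all special points $\nu$ maps $A$ onto $\bigoplus_\nu V^{\gamma_\nu}$.*

*(c) Fix a compact set in $\mathcal C$ missing the special points. Locally on $S$, there is a continuous family of linear operators $f\mapsto(u,e)$, bounded in sup norm, that solves $\bar\partial u-\iota e=f$ for continuous forms supported in that set.*

*Proof.* (a) Locally on $S$, choose a union $D$ of disjoint sections, missing the special points, with $R^1\pi_*L(D)=0$. Let $\beta':A'\to B'$ be the complex $\pi_*L(D)\to\pi_*(L(D)|_D)$. For $e'\in B'$, let $\widetilde{e'}$ be the corresponding principal part, cut off near $D$. Put
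$$j'u=u-\widetilde{\beta'u},\qquad \iota'e'=-\bar\partial\widetilde{e'},$$
where the derivative is taken off $D$. This is a fibrewise quasi-isomorphism to $\Gamma\to\Omega$.

Compose it with a chain map $[A\to B]\to[A'\to B']$ representing the identity of $R\pi_*L$. The resulting $(j,\iota)$ satisfies $\mathrm{ev}\,j-z=h\beta$ for a homotopy $h:B\to\mathbf V$. Choose a right inverse $s:\mathbf V\to\Gamma$ of $\mathrm{ev}$, and replace $(j,\iota)$ by $(j-sh\beta,\ \iota-\bar\partial sh)$. This proves (a) locally. The conditions are convex, so averaging over isotropy groups and a partition of unity give (a) globally.

(b) For $n\gg0$, the bundle $E=\pi_*(L\otimes\omega_{\log}^{2n})$ surjects onto the invariant parts of the fibres at all nodes simultaneously. By a partition of unity, choose a section $\tau$ of $\omega_{\log}^{-2n}$ that is fibrewise smooth and holomorphic near the special points, vanishes at the markings, and equals the canonical generator at the nodes. Stabilize by $E$, putting $je=\tau e$ and $\iota e=\bar\partial(\tau e)$. Since $z$ is onto, (b) follows.

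(c) By a partition of unity, assume $f$ is supported in a family $\Delta$ of coordinate discs. Since $\Delta$ is Stein and $R^1\pi_*L(D)=0$, there is a Cauchy kernel on $\mathcal C\times_S\Delta$ whose only additional poles are simple poles along $D$. Integrate it against $f$ and remove the principal parts along $D$ as above. This solves $\bar\partial u-\iota'e'=f$, with the required bound and continuity.

It follows that the kernel of $(u,e,e')\mapsto\bar\partial u-\iota e-\iota'e'$ is a vector bundle, isomorphic to $A'\oplus B$. By (a), it surjects onto $B'$. A splitting of this surjection lets us eliminate $e'$. ∎

Define $\iota^T\xi\in B^\vee$ by $\langle\iota^T\xi,e\rangle=\langle\xi,\iota e\rangle$. The map
$$\alpha_{\rm an}(m)=\iota^TdW(jm)\tag{4}$$
satisfies (P2) by (3), and (P3) by the Dolbeault description of Serre duality. By Lemma 1 we may use it to compute $\Phi$.

## 3. The analytic class

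We recall the construction of [FJR1, §§2–6].

**Cylinders.** The curves carry metrics with flat cylindrical ends and necks. Encode these by a continuous depth function $r:\mathcal C\to[0,\infty]$, infinite exactly at the special points. On a fibre, each component of $\{r>0\}$ is of one of two kinds:

- an *end* $(0,\infty]\times S^1$, with $r=s$;
- a *neck* $(0,\ell)\times S^1$, with $r=\min(s,\ell-s)$.

Here $\ell=\infty$ means two half-cylinders joined at a node, and circles at infinity are collapsed to points. We may replace $r$ by $(r-R)_+$ for any constant $R\geq0$. On a cylinder, $L$ is flat and unitary, with fibre $V$ and holonomy some $\gamma\in G$.

**The equation.** The perturbed Witten equation is
$$\bar\partial u=\xi(u)^*,\qquad \xi(u)=dW(u)+\mathbf b.\tag{5}$$
Here $\xi^*$ is the form written $-I_1(\bar\xi)$ in [FJR1], so that $\langle\xi,\xi^*\rangle=\|\xi\|^2$ is a positive multiple of the squared $L^2$ norm. The term $\mathbf b$ is a cut-off linear perturbation depending on a parameter $b$, and has $C^1$ norm $O(|b|)$.

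After shifting $r$, all cut-off functions of [FJR1] equal $1$ on the cylinders. There (5) reads
$$(\partial_s+i\partial_\theta)u=2\overline{\nabla F(u)},\qquad F=W+(\text{a linear form on }V^\gamma).$$
The parameter is *strongly regular*: each $F|_{V^\gamma}$ is Morse, and its critical values have distinct imaginary parts.

The flow of $2\overline{\nabla F}$ on $V^\gamma$ increases $\operatorname{Re}F$ and preserves $\operatorname{Im}F$. So no nonconstant flow line joins two critical points. The stable manifolds are the Lefschetz thimbles. They are properly embedded cells, and their Poincaré duals form a basis of $H_\gamma$.

Fix critical points $\kappa_i$ at the markings, with cooriented thimbles $\Lambda_i$ and duals $h_i$. Put $\Lambda=\prod\Lambda_i$. By definition [FJR1, §6.3], $c^{\rm FJR}(h_1,\dots,h_k)\cap[S]$ is the pushforward of the virtual class of the space of solutions of (5) with $\mathrm{ev}_iu=\kappa_i$. These solutions are continuous on the compact curve. The map $c^{\rm FJR}$ is independent of $b$, so $b$ may be taken arbitrarily small.

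**The virtual class.** We spell out three parts of the definition in the form we use.

1. *Branches.* The perturbation at broad necks is multivalued, and its branches are averaged [FJR1, §4.2]. Let $Y$ be the compact space of curves with a choice of branch. Locally it is a finite union of copies of a chart of $S$. Their weighted sum is a rational class $[Y]$ that pushes forward to $[S]$.

2. *Charts.* A Kuranishi chart is a solution space of $\bar\partial u=\xi(u)^*+\iota e$, with Kuranishi map $e$. Here $\iota$ maps a finite-dimensional complex space to $\Omega$ and makes the linearization surjective. The class is independent of this choice [FJR1, Corollary 6.1.5]; two choices are compared through their direct sum. Thus, if one vector bundle works at all solutions, the virtual class is its localized Euler class.

3. *Orientation.* In [FJR1, §§5.4, 6.1] the orientation is described briefly, by deforming to a complex linear operator, with sign following the thimbles. We take this to mean continuation, as the potential is switched off, from the complex orientation of the $\bar\partial$-problem and the coorientation of $\Lambda$. Lemma 5 shows that this is well defined.

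**Fibre integration.** Suppose $\mathcal T\to Y'$ is locally a product with $\mathbb R^n$ and has continuously oriented fibres. Suppose a section of a complex bundle on $\mathcal T$ has compact zero set. Integrating its localized Euler class along the fibres gives a class in $H^*(Y')$. This class commutes with base change and depends only on a neighbourhood of the zero set.

**Two estimates.** Since $q_l\le1/2$, quasi-homogeneity gives [FJR1, Lemma 3.2.1]
$$|v|\le C(1+|\nabla W(v)|).\tag{6}$$
Hence, uniformly for $|b|\le1$, we have $|\nabla F(v)|\ge2c|v|$ when $|v|\ge R$. Critical points $\kappa$ tend to $0$ with $b$, and Euler's identity gives $|F(\kappa)|\le C|b|$. Integrating along flow lines gives, on $\Lambda_i$,
$$\operatorname{Re}F(v)\le\operatorname{Re}F(\kappa_i)-c(|v|^2-R^2)_+.$$
Since $|F-W|\le C|b||v|$, it follows that
$$\operatorname{Re}F\le C|b|\quad\text{and}\quad\operatorname{Re}W\le C|b|\quad\text{on }\Lambda_i.\tag{7}$$

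## 4. Proof of Theorem A

### 4.1 Linear theory

Fix $j,\iota$ from Lemma 2, and shift $r$ so that $\iota$ is supported in $\{r=0\}$. Fix $0<\delta<1/|G|$ and put $\|\psi\|_\delta=\sup e^{\delta r}|\psi|$.

Cover $S$ by finitely many small charts $U$. The *long cylinders* over $U$ are the ends and the necks coming from nodes of the central fibre. We arrange that they have length greater than $2$, and that all other necks have bounded length.

On a long cylinder, let $\Pi$ be the circle average of the $V^\gamma$-component. Let $\chi$ be a smooth function of $r$ on the long cylinders, equal to $0$ near $r=0$ and to $1$ for $r\ge1$. Extend it by zero.

A continuous section $\psi$ is *centred* if $\|\psi\|_\delta<\infty$ and $\Pi\psi=0$ on the middle circle of every finite long neck. A family of such sections, or of forms, is called *continuous* if it is locally bounded in $\|\cdot\|_\delta$ and continuous off the special points.

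Since $jm$ is holomorphic on a long cylinder $\nu$, the average $\Pi(jm)$ is constant there. By Lemma 2(b), these constants define a surjection $A\to\bigoplus_\nu V^{\gamma_\nu}$ over a small $U$. Let $K$ be its kernel.

**Lemma 3.** *On centred sections, the map $(\psi,e)\mapsto\bar\partial\psi-\iota e$ has kernel $\{(jm,\beta m):m\in K\}$. On continuous forms it has a complex linear right inverse $Qf=(\psi,e)$, with $\|\psi\|_\delta+|e|\le C\|f\|_\delta$ uniformly over $U$. The operator $Q$ preserves continuous families.*

*Proof.* The nonzero Fourier exponents on a cylinder have absolute value at least $1/|G|$. So a bounded holomorphic section differs from its constant average by $O(e^{-\delta r})$. Together with Lemma 2(a), this identifies the kernel.

On the nonzero modes, $\partial_s+i\partial_\theta$ has a Green kernel on $\mathbb R\times S^1$ given by a geometric series. It is bounded by
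$$C(1+|\zeta|^{-1})e^{-|s|/|G|},\qquad\zeta=s+i\theta,\quad|\theta|\le\pi.\tag{8}$$
As $r$ is 1-Lipschitz, convolution with it is bounded both in the sup norm and in $\|\cdot\|_\delta$.

On each long cylinder, apply this kernel to $(1-\Pi)f$, extended by zero, and integrate $\Pi f$ from the middle circle. On a half-infinite cylinder, integrate from infinity. This gives a centred solution $\psi_1$ of $\bar\partial\psi_1=f$ on the cylinders, with a bound independent of their lengths.

The error $f-\bar\partial(\chi\psi_1)$ is supported where $r$ is bounded. Remove it by Lemma 2(c). The correction is holomorphic on the parts $r\ge1$ of the long cylinders. Remove its constant averages there by subtracting a suitable $(jm,\beta m)$. Continuity, also as $\ell\to\infty$, follows by dominated convergence. ∎

### 4.2 The deformation

Let $\vartheta$ be the radial retraction of each fibre of $L$ onto the ball of radius $\varepsilon$. We can make the Lipschitz constant of $u\mapsto dW(\vartheta u)$ as small as we wish. If all $q_l<1/2$, it suffices to shrink $\varepsilon$. Otherwise, first multiply $W$ by a small positive number. This changes neither $c^{\rm FJR}$, by the deformation axiom of [FJR1], nor $\Phi$, by rescaling $\alpha$.

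For $a\in[0,\infty]$ define
$$\rho_a=\min\big(1,(a-r)_+\big),\qquad n(u)=\big(\iota^TdW(\vartheta u)\big)^*\in B,$$
$$\mathcal N_a(u)=\rho_a\big(dW(\vartheta u)+\mathbf b\big)^*+(1-a)_+\,\iota\,n(u).$$
Let $\mathcal T$ be the space of tuples $(y,a,u,e)$, with $y\in Y$, $e\in B_y$ and $u$ a continuous section on the curve $C_y$, such that
$$\bar\partial u=\mathcal N_a(u)+\iota e\ \text{ off the special points},\qquad\mathrm{ev}\,u\in\Lambda.\tag{9}$$
Give sections the topology of uniform convergence on the family of curves: $u_n\to u$ if $u_n(p_n)\to u(p)$ whenever $p_n\to p$. For solutions of (5) this is the Gromov topology of [FJR1].

On a cylinder, (9) reads
$$(\partial_s+i\partial_\theta)u=\rho_aX(u),\qquad X(v)=2\overline{\nabla F(\vartheta v)}.$$
The field $X$ is tangent to $V^\gamma$. Let $\eta$ bound the Lipschitz constants of $X$, and of $\mathcal N_a$ in the norm $\|\cdot\|_\delta$.

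The order of choices matters. The constants in Lemma 3 and (8) do not involve $W$ or $b$. We fix $W$ and $\varepsilon$ so that $\eta$ is small relative to these constants and to $\delta$. We choose $b$ last. In particular, all critical points will have norm less than $\varepsilon$, so they are exactly the zeros of $X$ on $V^\gamma$.

A *trajectory* on a long cylinder is a continuous $V^\gamma$-valued function $x$, independent of $\theta$, with $x'=\rho_aX(x)$. Continuity is required at the special point too. On the $i$th end we also require $x(\infty)\in\Lambda_i$. Let $\mathcal R$ be the space of tuples $(y,a,x)$, with $y$ over $U$ and $x$ a trajectory on each long cylinder, topologized as above.

**Lemma 4.** *For every solution $u$ of (9) over $U$ there is a unique tuple of trajectories $x$ such that $u-\chi x$ is centred. On the long cylinders,*
$$|u-x|\le C\,\sup|u|\;e^{-\delta r}.\tag{10}$$
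*The resulting map $\mathcal T|_U\to\mathcal R$ is continuous.*

*Proof.* Treat the two halves of an infinite neck separately. Put $u_0=\Pi u$, $v=u-u_0$ and $\mu(s)=\sup_\theta|v|$. Since $(1-\Pi)X(u_0)=0$,
$$|(\partial_s+i\partial_\theta)v|\le2\eta\mu.$$
The section $\chi v$ is bounded and has no zero mode, so it is recovered from its derivative by the Green kernel. Thus
$$\chi\mu\le k*\big(2\eta\,\chi\mu+C\sup|u|\,1_{r\le1}\big),$$
where $k(s)$ is the integral of (8) over $\theta$. The positive operator $2\eta\,k*$ has norm at most $1/2$ in both the sup norm and the weighted norm. Iterating the inequality gives $\mu\le C\sup|u|\,e^{-\delta r}$.

Consequently $u_0'=\rho_a(X(u_0)+f)$ with $|f|\le\eta\mu$. Seek $x=u_0+d$, where
$$d(s)=\int_{s_*}^s\rho_a\big(X(u_0+d)-X(u_0)-f\big)\,ds'$$
and $s_*$ is the midpoint or infinity. The right side is a contraction in $\|\cdot\|_\delta$, with constant $\eta/\delta$. This gives existence and (10). At a special point, $x$ and $u$ have the same limit. So $x$ satisfies the matching and boundary conditions.

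On a finite neck, $x$ is determined by its value at the midpoint. On a half-infinite cylinder, Gronwall's inequality shows that distinct trajectories cannot approach each other faster than $e^{-\eta s}$. Since $\eta<\delta$, uniqueness follows.

If $u_n\to u$, the corresponding $x_n$ are bounded and equicontinuous. Every locally uniform limit satisfies (10) and the midpoint condition, so it equals $x$. By (10), the convergence is uniform. ∎

At $a=0$, equation (9) is $\bar\partial u=\iota(e+n(u))$. By Lemma 2(a), the fibre $\mathcal T_0$ is the pullback of $z^{-1}\Lambda\subset A$ to $Y$, via
$$u=jm,\qquad e=\beta m-n(jm).\tag{11}$$

**Lemma 5.** *The map $\mathcal T\to Y\times[0,\infty]$ is locally a product with a Euclidean space of dimension $2\operatorname{rk}A-\sum N_{\gamma_i}$. The orientation of the fibres of $z^{-1}\Lambda$ extends uniquely to a continuous orientation of all fibres.*

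*Proof.* **Step 1: trajectories.** On a long cylinder let $\tau=\int\rho_a\,ds$ be the total flow time. Where $\tau<\infty$, trajectories are parametrized by $x(0)\in V^\gamma$ on a neck and by $x(\infty)\in\Lambda_i$ on an end. These parametrizations also orient them.

If $\tau=\infty$, the trajectory takes a critical value $\kappa\in V^\gamma$, that is, a zero of $X$, at the special point. This zero is hyperbolic. By the Hartman–Grobman theorem, the flow near $\kappa$ is conjugate to its linearization on a product of a stable and an unstable ball, with coordinates $(v_-,v_+)$. Choose $s_1$ so that the trajectory lies in this box for $r\ge s_1$. Nearby trajectories then do so too.

On a neck, these trajectories are parametrized by $(v_-(s_1),v_+(\ell-s_1))$. Indeed, the linear boundary value problem has a unique solution for every flow time, including $\infty$, and its explicit formula is continuous in all parameters. On an end, take the box so small that it meets $\Lambda_i$ in $\{v_+=0\}$. The parameter is then $v_-(s_1)$.

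Thus $\mathcal R$ is locally a product over $Y\times[0,\infty]$. For finite $\tau$, the two parametrizations differ by the fixed conjugacy, by flows, and by the linear flow on $v_+$. The sign relating their orientations is therefore independent of $\tau$. So the orientation extends to $\tau=\infty$.

**Step 2: a homeomorphism $\mathcal T|_U\cong K\times_U\mathcal R$.** Write $u=\chi x+\psi$ as in Lemma 4. By Lemma 3, equation (9) is equivalent to
$$(\psi,e)=(jm,\beta m)+Q\big(\mathcal N_a(\chi x+\psi)-\bar\partial(\chi x)\big)\tag{12}$$
for a unique $m\in K$.

At $\psi=0$ the argument of $Q$ is bounded. It is supported where $r$ is bounded, because $x$ solves the equation on the cylinder. It is also $\eta$-Lipschitz in $\psi$. So (12) is a contraction, and has a unique solution for every $(m,x)$.

The Picard iterates are continuous families and converge locally uniformly in the parameters. Hence the solution depends continuously on $(y,a,m,x)$. The inverse map is continuous by Lemma 4 and (12). This gives the local product structure and the dimension.

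**Step 3: orientations.** Orient $K$ by its complex structure. At $a=0$ trajectories are constant, and Step 2 gives a homeomorphism
$$K\times\prod_{\text{long necks}}V^{\gamma_\nu}\times\Lambda\longrightarrow z^{-1}\Lambda$$
on each fibre. Replacing $n$ by $tn$, with $t\in[0,1]$, gives an isotopy of such homeomorphisms. At $t=0$ the map is the restriction of a complex linear isomorphism $K\oplus\bigoplus_\nu V^{\gamma_\nu}\to A$ compatible with the projections to $\mathbf V$. So it preserves orientation.

For $a<\infty$ the fibres of $\mathcal T$ are connected, by Steps 1 and 2. The orientations from different charts agree at $a=0$, and hence for all $a<\infty$. By the local product structure they also agree at $a=\infty$. The same argument gives uniqueness. ∎

### 4.3 Compactness

Let $\mathcal Z\subset\mathcal T$ be defined by $e=0$ and $\sup|u|\le\varepsilon$.

**Lemma 6.** *For small $b$, all sections in $\mathcal Z$, and all solutions of (5) with $\mathrm{ev}_iu=\kappa_i$, satisfy $\sup|u|\le\varepsilon/2$. Moreover $\mathcal Z$ is compact.*

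*Proof.* **Energy.** Let $u$ be a section of either kind, with $a=\infty$ in the second case. Apply Stokes' theorem to $W(u)+\mathbf b(u)$. The residues at nodes cancel. Those at markings have real part at most $C|b|$, by (7). Also $\bar\partial\mathbf b$ is supported in $\{r=0\}$. The equation therefore gives
$$\|\sqrt{\rho_a}\,\xi(u)\|^2+(1-a)_+|\iota^TdW(u)|^2\le C|b|\Big(1+\int_{r=0}|u|\Big).\tag{13}$$
For $a<1$ we have absorbed the term $\langle\mathbf b,\iota n(u)\rangle=O(|b|)$.

On $\mathcal Z$ the right side is $O(|b|)$. For a solution of (5), estimate (6) bounds it by $C|b|(1+\|\xi(u)\|)$, so again the left side is $O(|b|)$.

In the second case, (6) and (5) now bound $u$ and $\bar\partial u$ in $L^2$ on all discs of a fixed radius. Elliptic estimates bound $u$ locally in $W^{1,2}$, hence in every $L^p$. Since $dW$ is polynomial, they then bound $u$ in $W^{1,4}$. So in both cases the sections are uniformly bounded and uniformly equicontinuous in the cylindrical metric.

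**Smallness.** Take $b_n\to0$ and corresponding $(y_n,a_n,u_n)$. It suffices to show that $\sup|u_n|\to0$ along a subsequence. By (13) and equicontinuity, $\rho_{a_n}|dW(u_n)|^2\to0$ uniformly.

Suppose first that $\inf a_n>0$. Nondegeneracy gives $u_n\to0$ uniformly on $\{r\le a_n-t\}$ for every small $t>0$. By equicontinuity the same holds on $\{r\le a_n\}$. On the rest of the curve $u_n$ is holomorphic, and the maximum principle applies.

Suppose instead that $a_n\to0$. Then $\bar\partial u_n\to0$ uniformly, with support in $\{r\le1\}$. A subsequence converges to a holomorphic section $jm$ on a limit curve, where $\beta m=0$. The convergence is uniform by (10), since the trajectories are constant for $r\ge1$. By (13), $\alpha_{\rm an}(m)=0$. Lemma 1 gives $m=0$.

**Compactness.** Fix a small $b$ and take a sequence in $\mathcal Z$. Passing to a subsequence, we may assume that $(y_n,a_n)$ converges and that $u_n$ converges off the special points. By (10), it suffices to show that the trajectories $x_n$ converge uniformly along a subsequence. This is clear when their flow times are bounded.

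Otherwise choose $R$ so that $|x_n|<\varepsilon$ for $r\ge R$, which is possible by (10). There the $x_n$ are reparametrized gradient lines of the Morse function $\operatorname{Re}F$. On an end, prolong $x_n$ along $\Lambda_i$ to $\kappa_i$. The prolongations stay in a compact set, by the estimate preceding (7).

By the compactness theorem for gradient lines, a subsequence converges to a broken gradient line. No nonconstant line joins two critical points. So the limit involves just one critical point, which is $\kappa_i$ on the $i$th end. This is exactly uniform convergence to a trajectory. ∎

### 4.4 Conclusion

On the open set $\{\sup|u|<\varepsilon\}\subset\mathcal T$, the section $e$ of $B$ has compact zero set $\mathcal Z$. By Lemma 5, fibre integration gives a class in $H^*(Y\times[0,\infty])$. Its restrictions $c_0$ and $c_\infty$ to the two ends are equal.

**At $a=0$.** By (4) and (11), the section $e$ is $\mathcal D=\beta-\alpha_{\rm an}^*$. By (1), (7) and Lemma 1, every zero of $\mathcal D$ on $z^{-1}\Lambda$ has $\sup|jm|<\varepsilon$ once $b$ is small. So, by (2), $c_0$ is the pullback of $\Phi(h_1,\dots,h_k)$ to $Y$.

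**At $a=\infty$.** By Lemma 4, solutions converge exponentially to critical points at all special points. The only critical point in $\Lambda_i$ is $\kappa_i$. With Lemma 6, this shows that $\mathcal Z_\infty$ is the whole moduli space of [FJR1], with its branches.

The linearization of (9) differs from $(\psi,e)\mapsto\bar\partial\psi-\iota e$ by an operator of norm at most $\eta$. By Lemma 3 and a Neumann series, every smooth compactly supported form has an exponentially decaying preimage. As a map $L^p_1\oplus B\to L^p$, the linearization thus has dense range. It is Fredholm by [FJR1, Theorem 5.1.1], so it is onto.

Hence $(B,\iota)$ is an admissible obstruction bundle at every solution. The Kuranishi charts built from it inject continuously into the branches of $\mathcal T_\infty$. They have the same dimension, by the index formula of that theorem and Lemma 5. So they are open subsets, by invariance of domain. The virtual class, pushed forward to $Y$, is therefore $c_\infty\cap[Y]$.

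Now push the equality $c_\infty\cap[Y]=c_0\cap[Y]$ forward to $S$. This gives
$$c^{\rm FJR}(h_1,\dots,h_k)=\Phi(h_1,\dots,h_k).$$
The thimbles span each $H_{\gamma_i}$, so Theorem A follows. ∎

## 5. Proof of Theorem B(a)

From now on $(A,B,\alpha,\beta,z)$ are the algebraic data of [PV].

**Lemma 7.** *Pull these data back to a variety or stack on which $\langle\alpha,\beta\rangle=0$. Suppose that there $\alpha$ is a surjection $B\to\mathcal O(-D)$, with kernel $B'$, followed by the canonical section $t$ of an effective Cartier divisor $D$. Then, with supports in $\{\beta=0\}\cap D$,*
$$e(B,\mathcal D)=-\,e(B',\beta)\cup e(\mathcal O(D),t).$$

*Proof.* In $B=B'\oplus B'^\perp$, the components of $\mathcal D$ are $\beta$ and $-\alpha^*$. The map $*$ restricts to an antilinear isomorphism of line bundles $\mathcal O(D)\to B'^\perp$. It takes $t$ to $\alpha^*$ and reverses orientation. ∎

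Let $Z=w^{-1}(0)$ and $\xi\in IH_*(z^{-1}Z)$. The localized Gysin map of [KL, Theorem 3.2] is defined as follows. Let $\sigma$ be the normalized blow-up of $z^{-1}Z$ along the ideal of $\alpha$. Write the Borel–Moore class of $\xi$ as $\sigma_*\xi_1+\xi_2$, with $\xi_2$ supported on $\{\alpha=0\}$. The image of $\xi$ is
$$-\sigma_*\big(\xi_1\cap e(B',\beta)\cap e(\mathcal O(D),t)\big)+\xi_2\cap e(B,\beta)\in H_*(S).$$
By Lemma 7 and the projection formula, this equals
$$\xi\cap e(B,\mathcal D).\tag{14}$$

Next we identify the state spaces. Put $Z_\gamma=V^\gamma\cap W^{-1}(0)$ and consider the natural map
$$H^{BM}_{N_\gamma}(Z_\gamma)=H^{N_\gamma}(V^\gamma,V^\gamma\setminus Z_\gamma)\longrightarrow H_\gamma.\tag{15}$$
For $N_\gamma\ge1$ it is restriction, in reduced degree $N_\gamma-1$, from $V^\gamma\setminus Z_\gamma$ to the Milnor fibre. The monodromy is $J$. The Wang sequence shows that the image of (15) is $H_\gamma^J$. It also shows that (15) is injective unless $N_\gamma=2$, in which case its kernel is spanned by $[Z_\gamma]$.

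The Kiem–Li state space is the $G$-invariant primitive part of $IH_{N_\gamma}(Z_\gamma)=H^{BM}_{N_\gamma}(Z_\gamma)$ [KL, §2.5]. So (15) identifies it with $H_\gamma^G$.

Given insertions, Kiem and Li take their cross product, push it along $\prod Z_{\gamma_i}\subset Z$, pull it back by $z$, and apply the localized Gysin map. By (14) and Poincaré duality on $A$, the result is $\Phi(h_1,\dots,h_k)\cap[S]$, where the $h_i$ are the images of the insertions under (15). Theorem A completes the proof. ∎

## 6. Proof of Theorem B(b)

Choose a smooth projective variety $T$ surjecting onto $S$. Pullback to $T$ is injective on cohomology, so we may work over $T$.

We have $HH_*(\mathrm{MF}(V^\gamma,W))=\mathcal Q_\gamma$. The reduced theory of [PV] is obtained by forgetting equivariance; see [HPSV, §2.4] and [Po, §1.2]. Thus $\phi$ is the restriction to $G$-invariants of the map on Hochschild homology induced by
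$$\mathsf F:\mathrm{MF}(\mathbf V,w)\to\mathrm{MF}(T,0),\qquad E\mapsto p_*(z^*E\otimes\mathcal K).$$
Here $\mathcal K=\bigwedge^\bullet B^\vee$, with differential given by contraction with $\beta$ minus wedge product with $\alpha$. We normalize the Hochschild–Kostant–Rosenberg isomorphism so that Chern characters are the topological ones.

### 6.1 A common source for the two state spaces

For $N_\gamma\ge2$, choose a smooth projective variety $P_\gamma$ surjecting onto the orbifold $\mathbb PZ_\gamma=[(Z_\gamma\setminus0)/\mathbb C^*]$. Let $\widehat Z_\gamma$ be the total space of the pullback of $\mathcal O(-1)$ to $P_\gamma$. The weighted blow-down gives a proper map
$$f_\gamma:\widehat Z_\gamma\to Z_\gamma\subset V^\gamma,$$
under which the preimage of $0$ is the zero section. For $N_\gamma=0$, let both spaces be a point. For $N_\gamma=1$, both state spaces vanish and there is nothing to prove.

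Define two maps on $H^*(P_\gamma;\mathbb C)$.

- Let $\mathsf a_\gamma$, with values in $\mathcal Q_\gamma$, be induced on Hochschild homology by pullback to $\widehat Z_\gamma$ followed by $f_{\gamma*}$. Since $W\circ f_\gamma=0$, this is a functor from the $\mathbb Z/2$-folding of $D^b(P_\gamma)$ to $\mathrm{MF}(V^\gamma,W)$.
- Let $\mathsf b_\gamma(x)$ be the image in $H_\gamma\otimes\mathbb C$ of $f_{\gamma*}\big(x\operatorname{Td}(\widehat Z_\gamma)\cap[\widehat Z_\gamma]\big)$.

The image of $\mathsf b_\gamma$ is $H_\gamma^J\otimes\mathbb C$. To see this, write $n=N_\gamma\ge2$ and use the Gysin sequence
$$H_{n-2}(\mathbb PZ_\gamma)\to H_n^{BM}(Z_\gamma)\to H_{n-1}(\mathbb PZ_\gamma)\xrightarrow{\,c_1\,}H_{n-3}(\mathbb PZ_\gamma).$$
The last map is an isomorphism by hard Lefschetz, so the first is onto. Also $H_*(P_\gamma)\to H_*(\mathbb PZ_\gamma)$ is onto, and Todd classes are invertible. Now apply (15).

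**Lemma 8.** *For $x_i\in H^*(P_{\gamma_i};\mathbb C)$,*
$$\operatorname{Td}(R\pi_*L)^{-1}\mathsf F_*(\mathsf a x_1\otimes\dots\otimes\mathsf a x_k)=\Phi(\mathsf bx_1,\dots,\mathsf bx_k).\tag{16}$$

*Proof.* Let $P$, $\widehat Z$, $f$ and $x$ be the products over $i$. Then $\widehat Z$ is the total space of a vector bundle $E$ on $P$. The variety $M=A\times_{\mathbf V}\widehat Z$ is smooth. It has a smooth affine map $\mu:M\to P\times T$, whose relative tangent class is $E+A-\mathbf V$.

On $M$ we have $\langle\alpha,\beta\rangle=0$. So $\mathcal K$ is a 2-periodic complex there. It is exact off $\{\alpha=\beta=0\}$, which is a copy of $P\times T$.

By flat base change and the projection formula, the composite of $\mathsf F$ with the functors defining $\mathsf a$ is the Fourier–Mukai functor with kernel $\mu_*\mathcal K$. By [MS, Theorem 1.2], as restated in [Po, §2.4], it acts on Hochschild homology by
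$$x\mapsto\mathrm{pr}_{T*}\big(x\operatorname{Td}(P)\operatorname{ch}(\mu_*\mathcal K)\big).\tag{17}$$
The K-theory class of a 2-periodic complex is $[H^{\rm even}]-[H^{\rm odd}]$. We claim that
$$\operatorname{ch}(\mu_*\mathcal K)=\operatorname{Td}(E)\operatorname{Td}(A)\operatorname{Td}(B)^{-1}\,\mu_*e(B,\mathcal D).\tag{18}$$

Recall that the localized Chern character of the Koszul complex of a section $s$ of a bundle $B'$ is $e(B',s)\operatorname{Td}(B')^{-1}$. On components of $M$ where $\alpha\equiv0$, this and Riemann–Roch with supports [BFM] give (18).

On the other components, choose a projective birational map $\sigma:M'\to M$, with $M'$ smooth, on which Lemma 7 applies. Then $\mathcal O(D)\subset B^\vee$. The subcomplex $\mathcal O(D)\wedge\sigma^*\mathcal K$ is a shift of $\mathrm{Kos}(B',\beta)\otimes\mathcal O(D)$, and the quotient is $\mathrm{Kos}(B',\beta)$. A local splitting of $B^\vee$ shows that the connecting map on cohomology sheaves is multiplication by $\pm t$.

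Therefore, in K-theory with supports, $\sigma^*\mathcal K$ has the same class as the bounded complex
$$\mathrm{Kos}(B',\beta)\otimes[\mathcal O\xrightarrow{t}\mathcal O(D)],$$
with $\mathcal O$ in degree $0$. The localized Chern character of this complex is
$$-e(B',\beta)\,e(\mathcal O(D),t)\operatorname{Td}(B')^{-1}\operatorname{Td}(\mathcal O(-D))^{-1}.$$
By Lemma 7, this equals $\sigma^*\big(e(B,\mathcal D)\operatorname{Td}(B)^{-1}\big)$.

Since $R\sigma_*\mathcal O_{M'}=\mathcal O_M$, we have $\sigma_*[\sigma^*\mathcal K]=[\mathcal K]$ and $\sigma_*\operatorname{Td}(M')=\operatorname{Td}(M)$. Riemann–Roch with supports for $\mu\sigma$ now gives (18).

By (17) and (18), the left side of (16) is the pushforward from $M$ to $T$ of $x\operatorname{Td}(\widehat Z)\,e(B,\mathcal D)$. Push forward first to $A$. Base change along the submersion $z$ gives
$$p_*\big(z^*f_*(x\operatorname{Td}\widehat Z)\cup e(B,\mathcal D)\big),$$
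which is the right side. ∎

### 6.2 The isomorphism

Lemma 8 also holds with each $f_{\gamma_i}$ replaced by $g_if_{\gamma_i}$, for any $g_i\in G$. We may therefore replace $\mathsf a_\gamma$ and $\mathsf b_\gamma$ by their $G$-averages. Then $\mathsf a_\gamma$ takes values in $\mathcal Q_\gamma^G$, and $\mathsf b_\gamma$ maps onto $H_\gamma^G\otimes\mathbb C$. These two spaces have the same dimension, by Wall's theorem that $\mathcal Q_\gamma\cong H_\gamma\otimes\mathbb C$ as $G$-modules [Wa].

Apply (16) in genus zero with three markings, in the sectors $\gamma$, $\gamma^{-1}$ and that of the unit, and take degrees. This gives bilinear forms with
$$\langle\mathsf a_\gamma x,\mathsf a_{\gamma^{-1}}x'\rangle_{\rm PV}=\langle\mathsf b_\gamma x,\mathsf b_{\gamma^{-1}}x'\rangle_{\rm FJR}.$$
The form on the right is nondegenerate on $G$-invariants, by Theorem A and [FJR1, Theorem 1.2.5(7b)]. Since $\mathsf b_{\gamma^{-1}}$ is onto, $\mathsf a_\gamma x=0$ implies $\mathsf b_\gamma x=0$.

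So $\mathsf b_\gamma$ factors through the image of $\mathsf a_\gamma$. Comparing dimensions, $\mathsf a_\gamma$ is onto, and $\mathsf b_\gamma=\theta_\gamma\mathsf a_\gamma$ for a unique isomorphism $\theta_\gamma$. This isomorphism does not depend on $g$ or $k$, and it is the identity for narrow $\gamma$. Equation (16) and Theorem A now give Theorem B(b). ∎

**Proof of Corollary C.** Push Theorem B forward to $\overline{\mathcal M}_{g,k}$. The identifications preserve the unit. They preserve the pairing too, because it is a three-point class with one unit insertion.

The map $\Phi$ takes values in the single degree $2(\operatorname{rk}B-\operatorname{rk}A)+\sum N_{\gamma_i}$, which is the degree required by the dimension axiom. This gives statement 1.

The main theorem of [HPSV] identifies, for every invertible $W$ with maximal group, all correlators of the matrix factorization theory with the Saito–Givental correlators of the transposed polynomial, for a suitable primitive form. Transporting it by $\theta$ gives statement 2. ∎
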